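\documentclass[a4paper,11pt]{llncs}
\usepackage{amsmath,amsfonts}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\spnewtheorem{observation}{Observation}{\bf}{\it}

\begin{document}

\title{An Efficient Approximation Scheme for\\ Dynamic Storage Allocation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study the packing of rectangles whose horizontal positions are prescribed, with the aim of minimizing the height of the packing. This is the dynamic storage allocation problem. Its best known absolute approximation ratio has been $2+\eps$ since 2003. We give a deterministic algorithm with absolute ratio $1+\eps$ and running time $f(\eps)\,n^{O(1)}$, for every $\eps>0$. A fully polynomial scheme does not exist unless $\mathcal{P}=\mathcal{NP}$.
\end{abstract}

\section{Introduction}

An instance of \emph{dynamic storage allocation} is a list $I=\{r_1,\dots,r_n\}$ of rectangles, called items. Each item has a height and a prescribed horizontal interval, its \emph{lifetime}. Items may be moved only vertically. They must be placed above the horizontal axis without overlap, and the height of the packing is to be minimized. In the classical application the items are arrays that need contiguous memory during known periods of a computation.

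Harren and van Stee~\cite{HS} argued for absolute approximation ratios in rectangle packing, because these are meaningful on every input. For two-dimensional bin packing they obtained the ratio $2$, as did Jansen, Pr\"adel and Schwarz~\cite{JPS}, and this is optimal unless $\mathcal P=\mathcal{NP}$. For strip packing, Harren et al.~\cite{HJPS} obtained $5/3+\eps$, and no ratio below $3/2$ is possible under the same assumption. As noted in~\cite{HS}, a rectangle can be read as a job that needs consecutive machines for a period of time. Dynamic storage allocation is the version in which the starting times are given and the number of machines is minimized. For this version it has been open whether any absolute ratio above $1$ is hard to achieve.

Stockmeyer showed that the problem is strongly $\mathcal{NP}$-hard~\cite[Problem SR2]{GJ}. Kierstead~\cite{K88,K91} gave the first constant ratios, $80$ and $6$, and Gergov~\cite{G96,G99} improved them to $5$ and $3$. These algorithms are compared with the \emph{load}, the largest total height of items that are alive at the same time. Buchsbaum, Karloff, Kenyon, Reingold and Thorup~\cite{BKKRT} proved that the load can almost be attained if all items are small. If all items are large, dynamic programming is nearly optimal. Packing the two classes on top of each other gave them the ratio $2+\eps$, and we know of no later improvement. They also obtained approximation schemes for several special cases.

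In the related storage allocation problem the height is given and a most profitable subset has to be packed. M\"omke and Wiese~\cite{MW15,MW20} gave constant ratios for it, as well as a quasi-polynomial scheme with resource augmentation. There one may discard items of small total profit, which is not allowed in our problem. Kar, Khan and Wiese~\cite{KKW} studied the version with many bins and gave an asymptotic ratio of $2+\eps$ for bins of uniform height.

\paragraph{Our contribution.}
We present an efficient polynomial-time approximation scheme for dynamic storage allocation (Theorem~\ref{thm:main}). It makes no assumption on the heights or lifetimes. By strong $\mathcal{NP}$-hardness, the running time cannot also be polynomial in $1/\eps$ unless $\mathcal P=\mathcal{NP}$. The method extends to bin packing with prescribed horizontal positions: for any constant $q$, an instance that fits into $q$ unit bins can be packed into $q$ bins of height $1+\eps$ (Theorem~\ref{thm:bins}).

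From~\cite{BKKRT} we take the theorem on small items, the dynamic program, and the idea of boxing small items that are alive at a common time. We also use the shifting technique of Baker~\cite{Baker}. Our reuse of the space of one group of items for the next group is in the spirit of linear grouping~\cite{FL}. The new parts are a decomposition into constantly many levels (Section~\ref{sec:levels}) and a restructuring in which the threshold between large and small items varies from place to place (Section~\ref{sec:structure}).

\section{Tools and definitions}\label{sec:tools}

We may assume that the \emph{times} are $1,\dots,T$ with $T\le 2n$. An item $r$ has height $h(r)>0$, and its lifetime $J(r)$ is an interval of times. We say that $r$ \emph{contains} $t$, or is \emph{alive} at $t$, if $t\in J(r)$. A packing gives each item a position $y(r)\ge0$ such that the vertical ranges $(y(r),y(r)+h(r))$ of items with a common time are disjoint. The least possible height is $\opt(I)$.

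The \emph{load} of a set $S$ at time $t$ is the total height of its items that are alive at $t$. The load $L(S)$ is the maximum of this over all $t$. The \emph{cells} of a set $X$ of times are the maximal intervals of times that avoid $X$.

We use the following two results.

\begin{theorem}[Gergov~\cite{G99}]\label{thm:gergov}
Every instance satisfies $L(I)\le\opt(I)\le 3L(I)$.
\end{theorem}

\begin{theorem}[Buchsbaum et al.~\cite{BKKRT}]
An instance with load $L$ and maximum item height $h$ can be packed in polynomial time within height $(1+O((h/L)^{1/7}))L$.
\end{theorem}

The bound $L+O(h^{1/7}L^{6/7})$ is increasing in $L$ and $h$. Hence we get the following.

\begin{corollary}\label{cor:small}
For every $\delta>0$ there is a $\kappa>0$ such that, for all $\ell>0$, any set of items with load at most $\ell$ and heights at most $\kappa\ell$ can be packed in polynomial time within height $(1+\delta)\ell$.
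\end{corollary}

Instances without small items are handled as in~\cite{BKKRT}.

\begin{lemma}\label{lem:dp}
Let $\mu>0$ and $0<\eps\le1/10$. If all heights are at least $\mu$ and $\opt(I)\le3/2$, then a packing of height at most $(1+\eps)\opt(I)$ can be found in time $f(\eps,\mu)\,n^{O(1)}$.
\end{lemma}

\begin{proof}
Stretch an optimal packing vertically by $1+\eps$ and round each position up to a multiple of $\eps\mu$. Each item stays inside its stretched range. At any time at most $2/\mu$ items are alive, and each has at most $2/(\eps\mu)$ possible positions. So there are constantly many feasible placements for each time. Placements for consecutive times are compatible if they agree on the common items. Dynamic programming finds the best compatible sequence. \qed
\end{proof}

\begin{observation}\label{obs:mark}
If the times of an interval carry nonnegative weights of total at most $1$, we can mark fewer than $1/\zeta$ of them so that each maximal run of unmarked times has weight at most $\zeta$.
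\end{observation}

To see this, scan the interval. Whenever the accumulated weight exceeds $\zeta$, mark the current time and reset the sum.

\section{The algorithm: Overview}\label{sec:overview}

By Theorem~\ref{thm:gergov} we can scale the heights so that $L(I)=1/3$ and $1/3\le\opt(I)\le1$. The algorithm computes an instance $I^*$ in which all heights are at least a constant. It packs $I^*$ by Lemma~\ref{lem:dp} and converts the result into a packing of $I$. Most of the work lies in proving $\opt(I^*)\le\opt(I)+O(\eps)$.

The usual approach to such a statement is to set aside a range of medium heights, so that the small items are tiny compared with the gaps between the large ones. This fails here, because for every range there may be a time at which that range makes up the whole load. We therefore cut an optimal packing into thin horizontal bands, and each band chooses its own range at random. At a given time, the load that is set aside is then small with high probability.

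With constantly many bands, a union bound covers only constantly many times. So the choices must be renewed again and again, and long-lived items stand in the way of this. We sort the items into constantly many levels, such that most items of a level are short on the time scale of that level. The exceptions have small load on each level, but not in total. We deal with them by moving the exceptions of one level into the space vacated by those of earlier levels.

\paragraph{Constants.}
Let $\eps\le1/10$ with $1/\eps$ an integer, and put
\[
D=1/\eps,\qquad \delta=\eps^2/11,\qquad k=1/\delta .
\]
Let $\kappa\le\delta$ be a rational constant as in Corollary~\ref{cor:small}. Let $\rho<\kappa\delta/16$ be the reciprocal of an integer, and put
\[
F=\rho^{-(k+1)},\qquad N=(2k^2+1)(2F+1)^k,\qquad u_0=\eps .
\]
For $d=1,\dots,D$ in turn, define
\[
\tau_d=\kappa u_{d-1},\qquad b_d=\delta/B_d,\qquad \varphi_d=b_d/F,\qquad u_d=\kappa\varphi_d .
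\]
Here the integer $B_d$ is chosen such that $b_d\le\tau_d$, such that $\varphi_{d-1}/b_d$ is an integer if $d\ge2$, and such that
\begin{equation}\label{eq:B}
B_d\,(2N+1)\exp(-2\delta^2B_d)<1 .
\end{equation}
All these constants depend only on $\eps$. Note that
\begin{equation}\label{eq:order}
u_d\le\varphi_d\le b_d\le\tau_d\le\delta u_{d-1}\qquad\text{and}\qquad\tau_d\le\kappa\eps .
\end{equation}

\paragraph{Organisation.}
Section~\ref{sec:levels} defines the levels and replaces the exceptional items by placeholders. Section~\ref{sec:structure} restructures an optimal packing; this step is used only in the analysis. Section~\ref{sec:boxes} boxes the remaining small items and bounds $\opt(I^*)$. Section~\ref{sec:final} combines these results.

\section{Sorting the items into levels}\label{sec:levels}

In this section we only assume that $L(I)\le1$.

\subsection{Long and short items}

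We construct sets of times $\emptyset=X_0\subseteq X_1\subseteq\dots\subseteq X_D$. Suppose that $X_{d-1}$ is known, and let $R_d$ be the set of items that contain no time of $X_{d-1}$.

Put $x_1=1$. Given $x_i\le T$, let $x_{i+1}$ be the smallest integer $x>x_i$ such that the items of $R_d$ that contain both $x_i$ and $x$ have total height at most $\eps$. The sequence ends with $T+1$. We call the $x_i$ the \emph{main points} of level $d$. Every $p\in X_{d-1}$ is a main point. Indeed, no item of $R_d$ contains $p$, so $x_i<p$ implies $x_{i+1}\le p$.

An item of $R_d$ is \emph{long} if it contains two consecutive main points. A long item that meets $[x_i,x_{i+1}]$ contains one of the pairs $\{x_{i-1},x_i\}$, $\{x_i,x_{i+1}\}$ and $\{x_{i+1},x_{i+2}\}$. Hence these items have total height at most $3\eps$. Each of them has at most one endpoint in the open interval $(x_i,x_{i+1})$. Give this endpoint the height of the item as its weight, and mark times of $(x_i,x_{i+1})$ by Observation~\ref{obs:mark} with $\zeta=\delta$.

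Let $X_d$ consist of the main points up to $T$ and all marked times. The items of $R_d$ that contain a time of $X_d$ have \emph{level} $d$. Those among them that are not long are \emph{short}.

Every item receives a level. Otherwise some item would be alive at a time $t\notin X_D$. For each $d$ we would have $x_i<t<x_{i+1}$ for two consecutive main points of level $d$. By the choice of $x_{i+1}$, the items of $R_d$ that contain $x_i$ and $t$ have total height greater than $\eps$, and they all have level $d$. The load at $t$ would then exceed $D\eps=1$.

A long item that meets a cell of $X_d$ without containing it has an endpoint in that cell. So we have shown the following lemma.

\begin{lemma}\label{lem:levels}
The sets $X_d$ and the levels can be computed in polynomial time. They have the following properties.
\begin{enumerate}
\item[(a)] An item of level $d$ contains a time of $X_d$ and lies within a cell of $X_{d-1}$.
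\item[(b)] The long items of level $d$ have load at most $3\eps$. Those that meet a given cell of $X_d$ have total height at most $3\eps$. Those that meet it without containing it have total height at most $\delta$.
\item[(c)] A short item of level $d$ contains at most one main point of level $d$. Fewer than $k$ times of $X_d$ lie strictly between two consecutive main points.
\end{enumerate}
\end{lemma}

\subsection{Replacing the light items}

A long item of level $d$ is \emph{light} if its height is at most $\tau_d$. For a cell $Z$ of $X_d$, let $m_d(Z)$ be the total height of the light items of level $d$ that contain $Z$. Let $m_d^+(Z)$ be the total height of those that meet $Z$.

We remove all light items. For each $d\ge1$ and each cell $Z$ of $X_d$ we add $\lfloor m_d(Z)/u_d\rfloor$ \emph{placeholders} of height $u_d$ and lifetime $Z$. Let $\widehat I$ be the resulting instance.

\begin{lemma}\label{lem:reinsert}
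A packing of $\widehat I$ can be turned into a packing of $I$ in time $f(\eps)\,n^{O(1)}$. The items that are not light keep their positions, and the height grows by at most $4\eps$.
\end{lemma}

\begin{proof}
Let $\beta_d=4\eps-5\delta d$. We insert the light items level by level and maintain the following invariant. After level $d$, every cell $Z$ of $X_d$ owns empty rectangles with lifetime $Z$ and height $u_d$, of total height at least $\beta_d$. These are disjoint from each other and from all items and all placeholders of higher levels. For $d=0$ we put four rectangles of height $u_0=\eps$ on top of the packing.

Let $d\ge1$ and consider a cell $Z'$ of $X_{d-1}$. Put $\beta=\beta_{d-1}-2\delta$ and note that $\beta\ge3\eps$. Take the light items of level $d$ in $Z'$. For every cell $Z\subseteq Z'$ of $X_d$, add $\lfloor(\beta-m_d^+(Z))/u_d\rfloor$ \emph{fillers} of height $u_d$ and lifetime $Z$.

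By Lemma~\ref{lem:levels}(b) this set has load at most $\beta$. By~\eqref{eq:order} its heights are at most $\tau_d\le\kappa\beta$. Corollary~\ref{cor:small} packs it within height $(1+\delta)\beta\le(1-\delta)\beta_{d-1}$.

Cut this packing into horizontal slices of height $(1-\delta)u_{d-1}$, and assign each item or filler to the slice that contains its bottom edge. Since $\tau_d\le\delta u_{d-1}$, the content of a slice fits into one empty rectangle of $Z'$. There are enough of these rectangles.

A cell $Z\subseteq Z'$ of $X_d$ now takes over the rectangles of its fillers and of its placeholders. Their total height is at least
\[
(\beta-m_d^+(Z)-u_d)+(m_d(Z)-u_d)\ \ge\ \beta-\delta-2u_d\ \ge\ \beta_d .
\]
So the invariant is maintained. \qed
\end{proof}

\section{Restructuring a packing}\label{sec:structure}

Throughout this section we consider a packing of $I$ of height $H\le1$. Remove the light items from it. For every light item $r$ of level $d$ and every cell $Z\subseteq J(r)$ of $X_d$, keep the part of $r$ that lies above $Z$, and slice this part horizontally into \emph{pieces} of height at most $u_D$. The pieces count as items of level $d$ with lifetime $Z$. They are neither long nor short. Let $I'$ be the resulting set of items, with the positions inherited from the given packing.

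We label the items of $I'$ in $D$ rounds, without moving them. Each item will be \emph{fixed}, \emph{dropped}, or \emph{assigned} to a horizontal row. After round $d$, all items of level at most $d$ will have a label.

\subsection{One round}\label{sec:round}

Consider round $d$ and write $b=b_d$, $B=B_d$ and $\varphi=\varphi_d$. Divide the vertical range $[0,1]$ into $k$ \emph{belts} of height $\delta$, numbered $1,\dots,k$. Divide each belt into $B$ \emph{bands} of height $b$, and each band into $F$ \emph{lanes} of height $\varphi$. Each of the following steps applies only to items that are still unlabelled.

\begin{enumerate}
\item Fix all items of height greater than $\delta b$.
\item Drop all items that do not lie within a single band.
\item In belt $\sigma$, drop all items that contain a main point $x_i$ of level $d$ with $i\equiv\sigma\pmod k$.
\end{enumerate}

After Step~1 all long items of level $d$ in $I'$ are labelled, because their heights exceed $\tau_d\ge b$. Step~2 drops a load of at most $(1/b)\cdot\delta b=\delta$. Pieces of level $d$ and items of higher levels avoid $X_d$, so Step~3 drops only short items of level $d$. If one of these is alive at a time in $[x_i,x_{i+1})$, then its only main point is $x_i$ or $x_{i+1}$. It therefore lies in one of two belts, and Step~3 drops a load of at most $2\delta$.

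The \emph{epochs} of belt $\sigma$ are the cells of the set of main points $x_i$ with $i\equiv\sigma\pmod k$. A \emph{block} is a band together with an epoch of its belt. Every unlabelled item now lies in exactly one block.

Consider one block. From here on, items and cells are those within this block. We define sets of times $P_1\subseteq\dots\subseteq P_{k+1}$ and sets of items $W_1\subseteq\dots\subseteq W_{k+1}$. Let $P_1$ consist of the times of $X_d$ in the epoch. By Lemma~\ref{lem:levels}(c) we have $|P_1|\le2k^2$. Given $P_g$, let
\begin{itemize}
\item $W_g$ consist of the pieces of level $d$ and the items that contain a time of $P_g$;
\item $O_g(t)$ be the union of the lanes that meet an item of $W_g$ alive at time $t$.
\end{itemize}
All items of level $d$ in the block belong to $W_1$.

If an item of $W_g$ meets a cell of $P_g$, then it contains the first or the last time of that cell. So for each lane, the times $t$ of the cell at which the lane is not part of $O_g(t)$ form an interval. We obtain $P_{g+1}$ from $P_g$ by adding the endpoints of all nonempty intervals of this kind, over all cells and lanes. Then
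\begin{equation}\label{eq:constant}
O_g(t)\text{ is constant on every cell of }P_{g+1}.
\end{equation}
Moreover $|P_{g+1}|+1\le(2F+1)(|P_g|+1)$, and hence $|P_{k+1}|\le N$.

The last step depends on two numbers $g,i\in\{1,\dots,k\}$, which we choose for each block in Section~\ref{sec:choice}. Let $\gamma=\gamma_i=\rho^ib$, and divide the band into \emph{rows} of height $\gamma$. A row is \emph{active} at time $t$ if it contains a lane of $O_g(t)$.

\begin{enumerate}
\item[4.] \begin{enumerate}
\item Drop the items of $W_{g+1}\setminus W_g$.
\item Fix the items of height greater than $\gamma/\delta$.
\item Consider each item that meets an active row at some time of its lifetime. If it has height at most $\kappa\gamma$ and lies within one row, assign it to that row. Otherwise drop it.
\end{enumerate}
\end{enumerate}

Every item of $W_g$ meets an active row, so all items of level $d$ are now labelled. An item outside $W_{g+1}$ lives within a cell of $P_{g+1}$. By~\eqref{eq:constant}, the set of active rows does not change during its lifetime. This gives the following two properties.
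\begin{enumerate}
\item[(A)] A row is active whenever an item assigned to it is alive.
\item[(B)] An item that is still unlabelled meets no active row during its lifetime.
\end{enumerate}

\subsection{Choosing the thresholds}\label{sec:choice}

For each block, choose $g$ and $i$ independently and uniformly at random. Let $t$ be a time in the epoch of a block. We bound the load at $t$ of the items that Step~4 drops from this block.

Let $t^-\le t\le t^+$ be the nearest times of $P_{k+1}$ on either side of $t$, omitting one that does not exist. An item that is alive at $t$ and contains a time of $P_{k+1}$ also contains $t^-$ or $t^+$. Call an item \emph{medium} if its height lies in $(\kappa\gamma_i,\gamma_i/\delta]$. This range is contained in
\[
Q_i=[\kappa\gamma_i/8,\ 2\gamma_i/\delta].
\]
The intervals $Q_1,\dots,Q_k$ are pairwise disjoint because $\rho<\kappa\delta/16$. Pieces are never medium, since $u_D\le\kappa\varphi$. There are four kinds of dropped items.

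\textbf{Kind 1.} Items of $W_{g+1}\setminus W_g$.\\
Each of them contains a time of $P_{k+1}$. Their load at $t$ is thus at most $a_1$, the sum of the loads of $W_{g+1}\setminus W_g$ at $t^-$ and at $t^+$. These sets are disjoint for different $g$, and the band has height $b$. So $\mathbb E[a_1]\le2b/k$.

\textbf{Kind 2.} Medium items of $W_g$.\\
They also contain a time of $P_{k+1}$. Their load at $t$ is at most $a_2$, the sum of the loads of all medium items of the block at $t^-$ and at $t^+$. An item is medium for at most one $i$, so $\mathbb E[a_2]\le2b/k$.

\textbf{Kind 3.} Medium items outside $W_{g+1}$ that meet an active row.\\
Let $r$ be such an item, alive at $t$. It meets a row that is active at $t$. So every point of its vertical range has distance at most $h(r)+\gamma\le2\gamma/\delta$ from $O_g(t)$.

On the other hand, $r$ cannot cover an entire lane of $O_g(t)$, since it would then overlap an item of $W_g$. So every point in the middle half of its range has distance at least $h(r)/4-\varphi\ge\kappa\gamma/8$ from $O_g(t)$. Here we used $\varphi\le\rho\gamma$.

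The middle halves of the items alive at $t$ are disjoint. The load of this kind is therefore at most
\[
a_3=2\cdot\bigl|\{y\text{ in the band}:\ \mathrm{dist}(y,O_g(t))\in Q_i\}\bigr| ,
\]
where $|\cdot|$ denotes length. For fixed $g$ these sets are disjoint for different $i$. So $\mathbb E[a_3]\le2b/k$.

\textbf{Kind 4.} Items of height at most $\kappa\gamma$ that cross a boundary between rows.\\
Their load is at most $(b/\gamma)\cdot\kappa\gamma\le\delta b$.

\medskip
In total, the load dropped from the block at time $t$ is at most
\[
a(t)=\min\{b,\ a_1+a_2+a_3+\delta b\},\qquad\text{and}\qquad\mathbb E[a(t)]\le7\delta b .
\]
By~\eqref{eq:constant} and the definition of $t^\pm$, the function $a$ is constant on each cell of $P_{k+1}$, for every choice of $g$ and $i$. So the epoch splits into at most $2N+1$ intervals, independent of this choice, on each of which $a$ is constant.

Now take the $B$ blocks that share a belt and an epoch. For fixed $t$, their values $a(t)$ are independent and lie in $[0,b]$. By Hoeffding's inequality~\cite{Hoeffding}, their sum exceeds $8\delta bB=8\delta^2$ with probability at most $\exp(-2\delta^2B)$. The epoch splits into at most $B(2N+1)$ intervals on which all $B$ functions are constant. By~\eqref{eq:B} and a union bound, there is a choice for which the sum is at most $8\delta^2$ at all times of the epoch.

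We make such a choice for every belt and every epoch. There are $k$ belts, so Step~4 drops a load of at most $8\delta$. Together with Steps~2 and~3 this proves the following lemma.

\begin{lemma}\label{lem:drop}
The numbers $g$ and $i$ can be chosen such that the items dropped in each round have load at most $11\delta$.
\end{lemma}

\subsection{Forming containers}

After round $D$ all items are labelled. Consider a row of a block in some round. For every maximal interval of times during which an item assigned to this row is alive, we form a \emph{container}. It has this interval as its lifetime and the row as its vertical range, and it holds the items that are assigned to the row in this interval.

The \emph{core} of a fixed item $r$ is obtained by removing $\delta h(r)$ from both its top and its bottom. Cores are pairwise disjoint. We check that containers overlap neither each other nor the cores.

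\textbf{Case 1.} Two containers.\\
Containers of the same round are disjoint by construction. So let $C$ come from round $d$ and $C'$ from a later round, and suppose that they overlap at time $t$. Each grid of rows refines those of earlier rounds. Hence the row of $C'$ lies within the row of $C$.

The container $C'$ holds an item that is alive at $t$. This item was unlabelled after round $d$, and it lies in the block and the row of $C$. That row is active at $t$ by~(A), which contradicts~(B).

\textbf{Case 2.} A container $C$ of height $\gamma$ from round $d$, and a fixed item $r$.\\
Suppose that $C$ and $r$ overlap at time $t$. By (A) and (B), the item $r$ was fixed no later than round $d$. We claim that $h(r)>\gamma/\delta$.
\begin{itemize}
\item If $r$ was fixed in Step~4 of round $d$, then it lies in the block of $C$, and the claim holds by that step.
\item Otherwise $h(r)>\delta b_d$, because items fixed in an earlier round have height greater than $\varphi_{d-1}\ge b_d$. The claim then follows from $\gamma\le\rho b_d$ and $\rho<\delta^2$.
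\end{itemize}
The row of $C$ contains another item at time $t$, so it is not entirely covered by $r$. It therefore meets $r$ only within distance $\gamma<\delta h(r)$ of the top or the bottom of $r$, and it misses the core.

\medskip
All containers and cores lie below height $H+\delta$. Directly above this height we add one \emph{spare container} of height $\eps$ that is alive at all times, and we put all dropped items into it. By Lemma~\ref{lem:drop} their load is at most $11\delta D=\eps$. By~\eqref{eq:order} their heights are at most $\kappa\eps$.

Finally, pieces are too small to be fixed, and a piece of level $d$ is labelled by round $d$. We have proved the following lemma.

\begin{lemma}\label{lem:structure}
The items of $I'$ can be divided into fixed items and the contents of containers such that the following holds.
\begin{enumerate}
\item[(a)] The containers and the cores of the fixed items form a packing of height at most $H+\delta+\eps$. One container, the spare container, is alive at all times.
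\item[(b)] The items in a container of height $c$ have lifetimes within that of the container, heights at most $\kappa c$, and load at most $c$.
\item[(c)] All containers and fixed items have height at least $\varphi_D$. Each piece of level $d$ is in a container of height at least $\varphi_d$.
\end{enumerate}
\end{lemma}

In particular, at most $M=2/\varphi_D$ containers are alive at any time.

\section{Boxing the small items}\label{sec:boxes}

We now construct $I^*$ from $\widehat I$. The construction does not depend on any packing. Let
\[
K=3Dk,\qquad \zeta=\frac{\eps\varphi_D}{3KM},\qquad Y=\Bigl(\frac1\zeta+1\Bigr)^2,\qquad
u=\min\Bigl\{\frac{\eps\varphi_D}{2KY},\ \frac{\kappa\varphi_D}{2}\Bigr\}.
\]

A short item is \emph{tiny} if its height is less than $u$. The \emph{anchor} of a tiny item of level $d$ is the first time of $X_d$ that it contains. Tiny items with the same level and the same anchor form a \emph{group}. The \emph{span} of a group is the union of the lifetimes of its items.

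If the anchor of a group lies in $[x_i,x_{i+1})$, then by Lemma~\ref{lem:levels}(c) its span contains no time up to $x_{i-1}$ and none from $x_{i+2}$ on. Each interval $[x_i,x_{i+1})$ contains at most $k$ anchors of that level. Hence every time lies in the spans of at most $K$ groups.

Consider one group. Weight the left endpoints of its items by their heights, and mark times by Observation~\ref{obs:mark}. Also mark the smallest left endpoint. Round every left endpoint down to the nearest marked time. Round the right endpoints up in the same way. This gives at most $Y$ different \emph{rounded lifetimes}, all within the span. By the choice of the marks, we have the following for every time $t$:
\begin{quote}
$(*)$ The items of the group that contain $t$ after rounding, but not before, have total height at most $\zeta$.
\end{quote}

Items of one group with the same rounded lifetime form a \emph{type}. We stack the items of each type into \emph{boxes}, and close a box as soon as its height reaches $u$. If the last box is lower than $u$, we pad it to height $u$. A box has the rounded lifetime of its type, and its height lies in $[u,2u)$.

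Let $I^*$ be obtained from $\widehat I$ by replacing the tiny items by the boxes. All heights in $I^*$ are at least $\mu=\min\{u,u_D\}$. A packing of $I^*$ immediately gives a packing of $\widehat I$ of no greater height. Put $\Lambda=(1+\delta)(1+3\eps)$.

\begin{lemma}\label{lem:boxed}
If $I$ has a packing of height $H\le1$, then $\opt(I^*)\le\Lambda(H+\delta+\eps)$.
\end{lemma}

\begin{proof}
Start from Lemma~\ref{lem:structure}. By part~(c), all pieces and all tiny items are in containers. We change the contents of the containers in three steps. We show that each step raises the load in a container of height $c$ by at most $\eps c$.

First we replace the pieces by the placeholders. The pieces of level $d$ with lifetime $Z$ have total height $m_d(Z)$. A container that holds a total height $m$ of them receives up to $\lceil m/u_d\rceil$ of the corresponding placeholders. This accommodates all placeholders. If $m>0$, then the container has height $c\ge\varphi_d$, so $u_d\le\kappa c$. Each time lies in at most one cell per level. Thus the load grows by at most $D\kappa c\le\eps c$.

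Second we round the lifetimes of the tiny items. An item may then no longer lie within the lifetime of its container. In that case it contains the time just before or just after that lifetime, and we move it to the spare container. By $(*)$, the items moved from one group and one container have total height at most $2\zeta$. A group uses at most $M$ containers, because they are all alive at its anchor. At any time, the moved items therefore have load at most $2KM\zeta$. The rounding itself adds at most $K\zeta$ to the load of any container, again by $(*)$. The total increase is at most $3KM\zeta=\eps\varphi_D\le\eps c$.

Third we replace the items of each type by its boxes. Go through the containers that hold items of this type. Give each container boxes until their total height reaches that of its items of this type, or until the boxes run out. The last container takes all remaining boxes. No container gains more than $2u$ from one type, and at most $KY$ types are alive at any time. The load thus grows by at most $2KYu\le\eps c$. The boxes have height at most $2u\le\kappa c$.

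Every item of $I^*$ is now fixed or in a container. The content of a container of height $c$ has load at most $(1+3\eps)c$ and heights at most $\kappa c$. By Corollary~\ref{cor:small} it can be packed within height $\Lambda c$.

Stretch the packing of containers and cores vertically by the factor $\Lambda$. Each container then has room for its content. Since $\Lambda(1-2\delta)\ge1$, each core has room for its fixed item. \qed
\end{proof}

\section{The complete algorithm}\label{sec:final}

The algorithm consists of the following steps.
\begin{enumerate}
\item Scale the heights so that $L(I)=1/3$.
\item Compute the levels, and replace the light items by placeholders.
\item Box the tiny items to obtain $I^*$.
\item Pack $I^*$ by Lemma~\ref{lem:dp}.
\item Open the boxes, and insert the light items by Lemma~\ref{lem:reinsert}.
\end{enumerate}

Lemma~\ref{lem:boxed} with $H=\opt(I)\le1$ gives $\opt(I^*)\le3/2$, so Lemma~\ref{lem:dp} applies. Let $\lambda=(1+\eps)\Lambda\le1+5\eps$. Since $\opt(I)\ge1/3$, the final height is at most
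\[
\lambda\,(\opt(I)+\delta+\eps)+4\eps\ \le\ (1+5\eps)\opt(I)+6\eps\ \le\ (1+23\eps)\opt(I).
\]

The instance $I^*$ has at most $f(\eps)\,n$ items, and every step takes time $f(\eps)\,n^{O(1)}$. The random choices of Section~\ref{sec:choice} occur only in the analysis. Rescaling $\eps$ gives our main result.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a deterministic algorithm for dynamic storage allocation that computes a packing of height at most $(1+\eps)\opt(I)$ in time $f(\eps)\,n^{O(1)}$. The exponent of $n$ does not depend on $\eps$.
\end{theorem}

In the bin packing version, every item has to be placed in one bin and keeps its lifetime there.

\begin{theorem}\label{thm:bins}
For every fixed integer $q\ge1$ and every fixed $\eps_0>0$ there is a polynomial-time algorithm that either packs $I$ into $q$ bins of height $1+\eps_0$, or correctly reports that $I$ does not fit into $q$ bins of height $1$.
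\end{theorem}

\begin{proof}
Scale the heights by $1/q$. Choose $\eps\le\min\{1/10,\eps_0/(11q)\}$ such that $1/\eps$ is a multiple of $q$. Suppose that $I$ fits into $q$ bins. Stacking them gives a packing of height at most $H=1$ in which no item crosses a line $y=j/q$.

These lines are boundaries between belts, so no container or core of Lemma~\ref{lem:structure} crosses them. The proofs of Lemmas~\ref{lem:boxed} and~\ref{lem:dp} only stretch the packing and place items within stretched ranges. Hence $I^*$ has a packing of height at most $\lambda(1+\delta+\eps)$, with positions that are multiples of $\eps\mu$, in which no item crosses a line $y=\lambda j/q$ for $1\le j<q$.

The dynamic program can enforce these conditions. If $L(I)>1$, if $L(I^*)>2$, or if there is no such packing, we report failure. Otherwise we insert the light items by Lemma~\ref{lem:reinsert}. They go into placeholders and on top of the packing, so they cross none of these lines either. Cutting along the lines gives $q$ bins of height at most $1/q+11\eps\le(1+\eps_0)/q$. \qed
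\end{proof}

Already for $q=1$, the extra height cannot be avoided unless $\mathcal P=\mathcal{NP}$.

We have not tried to optimize $f$. One can take $\kappa=\Theta(\delta^7)$, which gives $1/\mu\le2^{\mathrm{poly}(1/\eps)}$. The dynamic program then makes $f$ doubly exponential in a polynomial of $1/\eps$.

\end{document}
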